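# Existence and uniqueness of the Plancherel measure for multidimensional Young diagrams

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$, and let an ideal of $\mathbb N^d$ grow at random, one point at a time, so that all histories leading to the same ideal are equally likely. We prove that there is exactly one such process in which every coordinate hyperplane receives a vanishing fraction of the points. For $d=2$ it is the Plancherel growth process. For $d\ge3$ this settles a problem of Vershik. The process has a limit shape, and it is the local limit of uniform standard tableaux of any large shape with small faces. We also give a sharp growth condition for uniqueness on a general poset.

## 1. Introduction

The Plancherel growth process is the basic example of a random Young tableau. It is *central*: given its shape after $n$ steps, the first $n$ boxes form a uniform standard tableau of that shape. By the theorems of Thoma [20] and of Vershik and Kerov [23], it is the only central process whose first row and first column grow sublinearly. Its limit shape was found in [14, 22].

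Centrality also makes sense for plane partitions and for diagrams of any dimension, and Vershik has raised the problem of finding the counterpart of the Plancherel process there. He described the central measures that concentrate along finitely many lines [21]. At the other extreme, where the diagram spreads in all directions, neither existence nor uniqueness has been established for any $d\ge3$, to our knowledge. Processes that appear to be asymptotically central have been studied numerically [10].

We prove existence and uniqueness in every dimension. One step of the proof applies to arbitrary posets. It extends the uniqueness theorem of Brightwell and Luczak [4] from bounded to sublinear incomparability.

Section 2 describes the problem and the method, and Section 3 states the results. Section 4 treats three examples. The proofs occupy Section 5.

### Notation

We write $\mathbb N=\{0,1,\dots\}$ and $\mathbf 1=(1,\dots,1)$, and $e_1,\dots,e_d$ is the standard basis. An *ideal* of a poset is a downward closed subset, and a *filter* is the complement of an ideal. "Increasing" is meant in the weak sense.

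A *diagram* is a finite ideal of $\mathbb N^d$. We identify it with the union of the cubes $x+[0,1)^d$. The symbol $|\cdot|$ denotes cardinality or Lebesgue measure. Subsets of $\mathbb R_+^d$ are taken up to null sets, with the distance $|D\triangle D'|$. Constants $C$ may change from line to line.

## 2. Problem statement

Let $P$ be a countably infinite poset in which every element lies above finitely many others. A *numbering* is a sequence $x_1,x_2,\dots$ of distinct elements such that every $\Lambda_n=\{x_1,\dots,x_n\}$ is an ideal. A law on numberings is *central*, or *order-invariant*, if for every $n$, given $\Lambda_n$, the sequence $(x_1,\dots,x_n)$ is a uniform linear extension of $\Lambda_n$. Such a law is determined by the laws of the $\Lambda_n$. It is *ergodic* if it is an extreme point of the set of central laws.

For $P=\mathbb N^2$, the classification of central laws rests on symmetric functions or on characters of the symmetric groups. Bufetov and Gorin [5] gave an approach through stochastic monotonicity for the dominance order. The limit shapes of standard tableaux are known through free probability [2] and through the bead model [19]. All these arguments use exact formulas, and none is available for $d\ge3$.

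Our proof has three steps.

1. Running a numbering backward preserves inclusion and scales the expected volume exactly. By the observation of Crandall and Tartar [8], it is therefore an $L^1$ contraction. Consequently a central law is determined by its macroscopic shape.
2. An entropy estimate shows that the macroscopic shapes range over a compact set. They evolve by a variational principle in the spirit of [7, 19].
3. On its attractor the rescaled contraction is an isometry, as in [9]. This makes the attractor stable under unions and intersections. Strict concavity of the surface tension then reduces it to a point.

Sheffield [16] proved the analogous strict convexity by cluster swapping, for isotropic or Lipschitz interactions. Our interaction is neither, and we use the equality case of the Brunn–Minkowski inequality instead.

## 3. Assumptions and main results

The first result holds for every poset $P$ as above.

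**Proposition 1.** *Let $\mu,\mu'$ be central laws on $P$. Let $W_n$ be the infimum of $\mathbb E|\Lambda_n\triangle\Lambda_n'|$ over all couplings. If $\liminf_n W_n/n=0$, then $\mu=\mu'$.*

Now take $P=\mathbb N^d$ with $d\ge2$. Consider a sequence $(A^n)$ of possibly random diagrams of deterministic sizes, and the following assumption.

**(A1)** $|A^n|\to\infty$, and $\mathbb E|A^n\cap\{x_i=0\}|/|A^n|\to0$ for $i=1,\dots,d$.

A central law is *diffuse* if $(\Lambda_n)$ satisfies (A1).

**Remark 1.** For $d=2$, diffuseness means that all Thoma parameters vanish. Assumption (A1) involves no rate, and no comparison between the extents of the diagram in different directions.

**Theorem 2.** *Let $d\ge2$.*

*(i) There is exactly one diffuse central law $\mu_d$ on $\mathbb N^d$. It is ergodic, and almost surely it numbers every point.*

*(ii) If $(A^n)$ satisfies (A1), then for every $k$ the first $k$ points of a uniform linear extension of $A^n$ converge in law to the first $k$ points under $\mu_d$.*

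*(iii) There is an ideal $\Omega_d\subset\mathbb R_+^d$ of volume $1$ such that $n^{-1/d}\Lambda_n\to\Omega_d$ in $\mu_d$-probability.*

**Remark 2.** For $d\ge3$ we obtain no formula for $\mu_d$ or $\Omega_d$. We also do not classify the central laws that are not diffuse.

## 4. Applications

### 4.1. Posets with sublinear incomparability

Let $I(x)$ be the set of elements incomparable to $x$. Brightwell and Luczak [4], building on [3], proved that there is a unique central law when $|I(x)|$ is bounded. They asked how far this hypothesis can be weakened. Put
$$k(n)=\sup\{|I(x)|:\ |\{y:y\le x\}|\le n\}.$$

*If $\liminf k(n)/n=0$, then $P$ has exactly one central law.* Indeed, all sets $I(x)$ are finite, so there are finitely many ideals of each size, and existence follows by compactness. If $A,B$ are ideals of size $n$ and $x\in A\setminus B$, then $B\setminus A\subset I(x)$. Thus $W_n\le2k(n)$, and Proposition 1 applies.

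The growth condition is sharp. Take two chains $(a_i)_{i\ge1}$ and $(b_j)_{j\ge1}$. Declare $a_i<b_j$ when $j>(1+\varepsilon)i$, and $b_j<a_i$ when $i>(1+\varepsilon)j$. Then $k(n)\le2\varepsilon n+1$. Choose between the chains by independent tosses of a coin whose bias is close to $1/2$. With positive probability the result is a numbering, and the law conditioned on this event is central. Different biases give different laws.

### 4.2. Boxes

A box with sides $N_1,\dots,N_d$ satisfies (A1) as soon as $\min_iN_i\to\infty$. The beginning of a uniform linear extension of a product of $d$ long chains therefore has a limit law, which does not depend on the ratios of the lengths.

### 4.3. The Young graph

The Plancherel process is central and diffuse, so it equals $\mu_2$. Its characterization by vanishing row and column frequencies is thus obtained without characters or symmetric functions.

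## 5. Proofs of Proposition 1 and Theorem 2

### 5.1. A contraction

For a finite poset $Q$, let $O(Q)$ be the polytope of increasing maps $Q\to[0,1]$, and let $v(Q)$ be its volume. Let $t^Q$ be uniform on $O(Q)$, and put $Q(s)=\{t^Q\le s\}$.

The polytope is a union of congruent simplices, one for each linear extension [18]. Hence $Q(s)$ is an initial segment of a uniform linear extension, with an independent $\mathrm{Bin}(|Q|,s)$ length. Given $Q(s)=A$, the restriction of $t^Q/s$ to $A$ has the law of $t^A$. We call this the Markov property.

For a central law, put $\tilde\Lambda_T=\Lambda_{N_T}$, where $(N_T)$ is an independent Poisson process of rate $1$. Given $\tilde\Lambda_T=A$, the set $\tilde\Lambda_{sT}$ has the law of $A(s)$.

**Lemma 3.** *(i) If $A$ is an ideal of a finite poset $B$, there is a coupling with $t^B\le t^A$ on $A$. If $A$ is a filter, there is one with $t^B\ge t^A$ on $A$.*

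*(ii) For finite ideals $A,B$ of $P$, there is a coupling with $\mathbb E|A(s)\triangle B(s)|\le s|A\triangle B|$.*

*Proof.* The set $O(A)$ is a sublattice of $[0,1]^A$, so its uniform law satisfies the FKG inequality [12]; Shepp [17] used this inequality for linear extensions. If $A$ is an ideal and the values of $t^B$ off $A$ are given, the restriction of $t^B$ to $A$ is distributed as $t^A$ conditioned on a decreasing event. This proves (i) for ideals. For filters, replace $t$ by $1-t$.

For (ii), put $U=A\cup B$ and couple so that $A(s),B(s)\subset U(s)$. Then $|A(s)\triangle B(s)|\le2|U(s)|-|A(s)|-|B(s)|$, and the right side has mean $s|A\triangle B|$. ∎

*Proof of Proposition 1.* Fix $T>0$. By Lemma 3, the laws of $\Lambda_n(T/n)$ and $\Lambda_n'(T/n)$ are within $TW_n/n$ in total variation. They converge to the laws of $\tilde\Lambda_T$ and $\tilde\Lambda_T'$, which therefore coincide. Conditioning on the cardinality shows that $\Lambda_k$ and $\Lambda_k'$ have the same law for every $k$. ∎

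### 5.2. Mass near the coordinate hyperplanes

Put $a=1/(4d)$. We use the bound of [1]: for $q\ge2$, at most $\exp(C\ell^{1-1/q})$ ideals of $\mathbb N^q$ have at most $\ell$ points.

**Lemma 4.** *Let $A$ be a diagram with $n$ points, let $k\ge1$ be an integer, and let $S=\{x_i<k\}$. Then, with $C=C(d)$,*
$$\mathbb E|A(1/2)\cap S|\le\tfrac12|A\cap S|+Ck^an^{1-a/d}.\tag{1}$$

*Proof.* Take $i=1$. Put $R=n^{1/d}$ and $\eta=k/R$, so that the error term is $Cn\eta^a$. We may assume $\eta\le1$. Let $H=\lceil\sqrt\eta R\rceil$ and $m=\lceil R\rceil$, so that $k\le H\le2\sqrt\eta R$. Define
$$L_h=\{y:(h,y)\in A\},\qquad Q_h=L_h\setminus L_H,\qquad Q=\{(h,y):h<H,\ y\in Q_h\}.$$
The set $Q$ is a filter of $A$, and $S\cap(A\setminus Q)$ has $k|L_H|\le kn/H\le n\sqrt\eta$ points. By Lemma 3,
$$\mathbb E|A(1/2)\cap S|\le n\sqrt\eta+\mathbb E|Q(1/2)\cap S|.$$

The polytope $O(Q)$ is a subset of $\prod_{h<H}O(Q_h)$. Let $e^{-\kappa}$ be its relative volume. Under the uniform law on the product, the number of points of $Q\cap S$ with value at most $1/2$ is binomial. Hoeffding's lemma and the entropy inequality give
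$$\mathbb E|Q(1/2)\cap S|\le\tfrac12|Q\cap S|+\sqrt{n\kappa/2}.$$
It remains to show that $\kappa\le Cn\eta^{1/(2d)}$.

Each $Q_{h+1}$ is an ideal of $Q_h$. So we can couple the maps $t_h=t^{Q_h}$ with $t_h\le t_{h+1}$ on $Q_{h+1}$. Put $\xi_h=\lfloor mt_h\rfloor$. Given all the $\xi_h$, draw $\tilde t_h$ independently, from the law of $t_h$ given $\xi_h$. The map
$$(h,y)\mapsto\frac{m\tilde t_h(y)+h}{m+H}$$
belongs to $O(Q)$, because $m\tilde t_h<\xi_h+1\le m\tilde t_{h+1}+1$. Its differential entropy is at most $\log v(Q)$. Conditioning on $(\xi_h)$ bounds the same entropy below by
$$\sum_h\big(\log v(Q_h)-\mathrm{Ent}(\xi_h)\big)-nH/m,$$
where $\mathrm{Ent}$ is Shannon entropy. Hence $\kappa\le nH/m+\sum_h\mathrm{Ent}(\xi_h)$.

The map $\xi_h$ is determined by the $m$ nested ideals $L_H\cup\{\xi_h\le j\}$ of $\mathbb N^{d-1}$, all contained in $L_h$. For $d\ge3$, concavity gives
$$\sum_h\mathrm{Ent}(\xi_h)\le CmH(n/H)^{1-1/(d-1)}\le Cn(H/R)^{1/(d-1)}.$$
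For $d=2$ we have $\mathrm{Ent}(\xi_h)\le\log\binom{|L_h|+m}{m}\le2\sqrt{m|L_h|}$, and the sum is at most $2\sqrt{mHn}\le Cn\eta^{1/4}$. In both cases $\kappa\le Cn\eta^{1/(2d)}$. ∎

**Corollary 5.** *If $(A^n)$ satisfies (A1), the uniform linear extensions of $A^n$ have subsequential limits in law. Every such limit is a diffuse central law and satisfies*
$$\mathbb E|\tilde\Lambda_T\cap\{x_i<k\}|\le Ck^aT^{1-a/d}\qquad(T>0,\ k\ge1).\tag{2}$$
*In particular, diffuse central laws exist, and all of them satisfy (2).*

*Proof.* There are finitely many diagrams of each size, so limits exist, and they are central. Iterate (1), using the Markov property and Jensen's inequality. The errors form a geometric series. Rounding $s$ up to a power of $1/2$, we obtain for all $s\in(0,1]$
$$\mathbb E|A(s)\cap S|\le2s|A\cap S|+Ck^a(s|A|)^{1-a/d}.$$
Take $A=A^n$ and $s=T/|A^n|$, and note that $|A\cap S|\le k|A\cap\{x_i=0\}|$. Fatou's lemma gives (2). Since $|\tilde\Lambda_n\triangle\Lambda_n|=|N_n-n|$, the case $k=1$ implies diffuseness. For the last sentence of the statement, take cubes, and then $A^n=\Lambda_n$. ∎

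### 5.3. The surface tension

Linear images of the uniform law on a convex body are log-concave. We use three further facts.

**(F1)** A log-concave density $f$ on $\mathbb R^K$ with mean $c$ satisfies $\sup f\le e^Kf(c)$ [11]. Consequently, the image of its support under the homothety of centre $c$ and ratio $\theta\le1$ has mass at least $(\theta/e)^K$.

**(F2)** A nonnegative log-concave variable $Z$ satisfies $\mathbb EZ^2\le2(\mathbb EZ)^2$. It also satisfies $\mathbb P[Z\le\varepsilon\,\mathbb EZ]\le C\varepsilon$ [13].

**(F3)** Two densities $\rho,\rho'$ on $\mathbb R^K$ have a coupling $(W,W')$ whose midpoint $W''$ has a density $\rho''$ with $\rho''(W'')\le\sqrt{\rho(W)\rho'(W')}$ almost surely [15].

For $p\in(0,\infty)^d$, let $\Pi_m(p)$ be the polytope of increasing maps $t:\mathbb Z^d\to\mathbb R$ such that $t(0)=0$ and $t(x)-p\cdot x$ is $m\mathbb Z^d$-periodic. Its dimension is $m^d-1$. If $X$ is uniform on it, the increments of $X$ are stationary, so $\mathbb EX(x)=p\cdot x$.

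For $p\in\mathbb R_+^d$, let $Z_m(p,\varepsilon)$ be the volume of the set of increasing maps on $\{0,\dots,m-1\}^d$ that stay within $\varepsilon m$ of $p\cdot x$.

We shall twice use the following *gluing* remark. Split the lattice into boxes $mz+\{0,\dots,m-1\}^d$. Suppose $t$ is increasing on each box and stays within $\varepsilon m$ of a fixed increasing function. Then adding $2\varepsilon m\sum_iz_i$ on box $z$ makes $t$ increasing.

**Lemma 6.** *The limit $\sigma(p)=\lim_mm^{-d}\log|\Pi_m(p)|$ exists. The function $\sigma$ is increasing and concave, and*
$$\sigma(\lambda p)=\sigma(p)+\log\lambda,\qquad0\le\sigma(p)-\log\min_ip_i\le1.\tag{3}$$
*Put $\sigma=-\infty$ on the boundary of $\mathbb R_+^d$. Then, for $p\in\mathbb R_+^d$ and $\varepsilon>0$,*
$$\sigma(p)\le\liminf_m\frac{\log Z_m(p,\varepsilon)}{m^d}\le\limsup_m\frac{\log Z_m(p,\varepsilon)}{m^d}\le\sigma(p+2\varepsilon\mathbf 1).\tag{4}$$

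*Proof.* The function $\log|\Pi_m(p)|$ is increasing in $p$, since one can add a linear function. It is concave by the Brunn–Minkowski inequality. It grows by $(m^d-1)\log\lambda$ when $p$ is multiplied by $\lambda$.

Adding periodic noise with values in $[0,\min_ip_i]$ to $p\cdot x$ gives the lower bound in (3). Keeping only the constraints along lines of direction $e_i$ gives the upper bound.

A map counted by $Z_m(p,\varepsilon)$ extends to an increasing map with periodic increments and slope $p+2\varepsilon\mathbf 1$. Thus
$$Z_m(p,\varepsilon)\le2\varepsilon m\,|\Pi_m(p+2\varepsilon\mathbf 1)|.\tag{5}$$
Conversely, let $X$ be uniform on $\Pi_m(p)$. Consider its values at the points with coordinates $\lfloor jm/J\rfloor$, $0\le j\le J$, for a fixed large $J$. By (F1), all these values are within $\varepsilon m/4$ of their means with probability bounded below in $m$. By monotonicity, $X$ is then within $\varepsilon m/2$ of $p\cdot x$ on the whole box. Adding a constant in $[0,\varepsilon m/2]$ gives, for large $m$,
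$$Z_m(p,\varepsilon)\ge c(p,\varepsilon)|\Pi_m(p)|,\qquad c(p,\varepsilon)>0.\tag{6}$$

Now tile a box of side $m'$ by boxes of side $m$ and glue. On incomplete boxes use $p\cdot x$ plus small noise. This gives
$$\liminf_{m'}m'^{-d}\log Z_{m'}(p+2\varepsilon\mathbf 1,\varepsilon)\ge m^{-d}\log Z_m(p,\varepsilon).$$
By (5) and (6), the lower limit of $m^{-d}\log|\Pi_m|$ at $p+4\varepsilon\mathbf 1$ is at least its upper limit at $p$. Monotonicity and homogeneity let us send $\varepsilon$ to $0$. So the limit exists, and (4) follows from (5) and (6). ∎

**Proposition 7.** *The function $\sigma$ is strictly concave on $(0,\infty)^d$.*

*Proof.* For convex bodies $K,K'\subset\mathbb R^q$, put
$$\beta(K,K')=\log\frac{|(K+K')/2|}{\sqrt{|K||K'|}}\ge0.$$
For a nonzero linear form $\ell$, let $\bar\ell(K)$ be its mean over $K$. We first claim that
$$\min_K\ell=\min_{K'}\ell=0\ \text{ and }\ \bar\ell(K')\ge(1+\eta)\bar\ell(K)\quad\Longrightarrow\quad\beta(K,K')\ge c(q,\eta)>0.\tag{7}$$

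Suppose not. Translate both centroids to $0$, apply a linear map that makes $K$ isotropic, and normalize $\ell$. The hypothesis becomes $-\min_{K'}\ell\ge(1+\eta)(-\min_K\ell)$. Along a sequence with $\beta\to0$, the Brunn–Minkowski inequality gives $|K'|/|K|\to1$. The bodies $K'$ stay bounded, since $|K+K'|$ does. A subsequential limit is an equality case with equal volumes and equal centroids. So $K'=K$ in the limit, which contradicts the hypothesis.

Let $p\ne p'$, say $p_1'>p_1$, and put $p''=(p+p')/2$. Let $r$ be a large integer, $L=r+2$, and $m$ a multiple of $L$. The *skeleton* of the torus consists of the sites having a coordinate divisible by $L$. Its complement consists of $(m/L)^d$ pairwise nonadjacent cubic cells $\Gamma$.

Under the uniform law on $\Pi_m(p)$, given the skeleton values $w$, the cells are independent and uniform on polytopes $K_\Gamma(w)$. The skeleton has density $\rho(w)=\prod_\Gamma|K_\Gamma(w)|/|\Pi_m(p)|$. Use primes for the slopes $p'$ and $p''$. The constraints are linear, so
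$$K_\Gamma''\big((w+w')/2\big)\supset\big(K_\Gamma(w)+K_\Gamma'(w')\big)/2.$$
Couple the skeletons by (F3), and write $K_\Gamma=K_\Gamma(W)$ and $K'_\Gamma=K'_\Gamma(W')$. By Jensen's inequality,
$$|\Pi_m(p'')|\ge\mathbb E\frac{\prod_\Gamma|K''_\Gamma(W'')|}{\sqrt{\rho(W)\rho'(W')}}\ge\sqrt{|\Pi_m(p)||\Pi_m(p')|}\,\exp\sum_\Gamma\mathbb E\beta(K_\Gamma,K'_\Gamma).\tag{8}$$

Fix a cell $\Gamma=z+\{0,\dots,r\}^d$ and put $\ell(t)=t(z+e_1)-t(z)$. Then $\mathbb E\bar\ell(K_\Gamma)=p_1$ and $\mathbb E\bar\ell(K'_\Gamma)=p_1'$. By (F2), $\mathbb E\bar\ell(K'_\Gamma)^2\le2p_1'^2$. Choose $\eta>0$ with $(1+\eta)p_1<p_1'$. The Cauchy–Schwarz inequality gives
$$\mathbb P\big[\bar\ell(K'_\Gamma)\ge(1+\eta)\bar\ell(K_\Gamma)\big]\ge\alpha:=\frac{(p_1'-(1+\eta)p_1)^2}{2p_1'^2}.$$

Next, suppose that a configuration $X$ satisfies $X(z+re_i)\ge X(z+e_1)$ for all $i$. Replace $X(x)$ by $\max(X(x),X(z+e_1))$ at all $x\ge z$. This changes $X$ only inside $\Gamma$, keeps it increasing, and makes $\ell$ vanish. Hence $\min_{K_\Gamma}\ell=0$.

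By (F2) and Markov's inequality,
$$\mathbb P[X(z+re_i)<X(z+e_1)]\le\mathbb P[X(z+re_i)-X(z)\le\sqrt r]+\mathbb P[\ell(X)>\sqrt r]\le C/\sqrt r.$$
The same bound holds for $p'$. For a large fixed $r$, the hypotheses of (7) thus hold in each cell with probability at least $\alpha/2$. Letting $m\to\infty$ in (8) gives $\sigma(p'')>(\sigma(p)+\sigma(p'))/2$. ∎

### 5.4. The macroscopic evolution

Let $\mathcal K_M$ be the set of ideals $D\subset\mathbb R_+^d$ with $|D|\le M$ and
$$|D\cap\{x_i<r\}|\le Mr^{a/2}\qquad\text{for all } r>0\text{ and all } i.$$
Put $\mathcal K=\bigcup_M\mathcal K_M$. Every $x\in D$ has $\prod_ix_i\le|D|$. Hence, on $\mathcal K_M$,
$$|D\setminus[0,L]^d|\le CL^{-a/(2d)}\qquad(L\ge1).\tag{9}$$
By Helly's selection theorem, $\mathcal K_M$ is compact. In this subsection $C$ may depend on $M$.

For a scale $R\ge1$ and a finite $Q\subset\mathbb N^d$, put $G(Q)=R^{-d}\log(R^{|Q|}v(Q))$.

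**Lemma 8.** *Let $A$ be a diagram with $R^{-1}A\in\mathcal K_M$. For every subset $Q\subset A$ and every diagram $A'\subset A$,*
$$|G(Q)|\le C(|Q|/R^d)^{1/2},\qquad|G(A)-G(A')|\le C(|A\setminus A'|/R^d)^{1/2}.$$

*Proof.* Put $\theta=|Q|/R^d$. Assign each site of $A$ to the line through it in the direction of a largest coordinate. Such a line either has all its fixed coordinates below $R$, or contains at least $R$ sites of $A$. So at most $CR^{d-1}$ lines are used. A chain of $j$ sites has $v=1/j!$, and Jensen's inequality gives $G(Q)\le\theta\log(C/\theta)$.

For the lower bound, give the sites with coordinate sum $l$ arbitrary values in $[l/(R+l),(l+1)/(R+l+1)]$. Then
$$G(Q)\ge-2R^{-d}\sum_{x\in Q}\log\Big(2+\sum_ix_i/R\Big)\ge-C\sqrt\theta,$$
by the Cauchy–Schwarz inequality and (9).

Finally, with $Q=A\setminus A'$,
$$\binom{|A|}{|Q|}^{-1}v(A')v(Q)\le v(A)\le v(A')v(Q),$$
which gives the second estimate. ∎

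For $D\in\mathcal K$, let $\mathcal M(D)$ be the set of increasing maps $\mathbb R_+^d\to[0,1]$ equal to $1$ off $D$. It is compact for the $L^1$ distance. Increasing maps are differentiable almost everywhere [6]. Put
$$\mathcal E_D(t)=\int_D\sigma(\nabla t),\qquad V(D)=\sup_{\mathcal M(D)}\mathcal E_D.$$
The decomposition into lines used in Lemma 8 shows that $\int_D\min_i\partial_it\le C$. By (3), the positive part of $\sigma(\nabla t+\varepsilon\mathbf 1)$ is therefore integrable on $D$ for every $\varepsilon\ge0$.

**Proposition 9.** *Let $D\in\mathcal K$ have positive volume.*

*(i) $V(D)$ is finite and is attained at a unique $t_D$. The function $V$ is continuous on each $\mathcal K_M$.*

*(ii) For $0<s<1$, the set $\Phi_sD=\{t_D\le s\}$ has volume $s|D|$. If $R\to\infty$ and diagrams $A$ satisfy $R^{-1}A\to D$, then $R^{-1}A(s)\to\Phi_sD$ in probability.*

*Proof.* Let $A$ be the largest diagram contained in $RD$. The boundary of an ideal is null, so $R^{-1}A\to D$. By Lemma 3 it suffices to treat this choice. After rescaling and extending by $1$, we view $O(A)$ as a subset of $\mathcal M(D)$.

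*Upper bound.* Fix $t\in\mathcal M(D)$ and $\varepsilon>0$, and put $g=\sigma(\nabla t+2\varepsilon\mathbf 1)$. For almost every $x\in D$, every small enough cube $U$ of centre $x$ and side $r$ has these properties:

- the doubled cube lies in $D$;
- on the doubled cube, $t$ is within $\varepsilon r/4$ of its tangent map at $x$;
- $r^dg(x)\le\int_Ug+\varepsilon r^d$.

By Vitali's theorem, finitely many disjoint such cubes cover $D$ up to measure $\theta$. By monotonicity, every $t'$ in a small enough $L^1$ neighbourhood $\mathcal N$ of $t$ is within $\varepsilon r/2$ of the tangent map on each $U$. Apply (4) on these cubes and Lemma 8 to the remaining sites. This gives
$$\limsup_RR^{-d}\log\big(R^{|A|}\,|O(A)\cap\mathcal N|\big)\le\int_{\bigcup U}g+\varepsilon|D|+C\sqrt\theta.\tag{10}$$
As $\theta\to0$ and then $\varepsilon\to0$, the right side tends to $\mathcal E_D(t)$.

*Lower bound.* Fix $t\in\mathcal M(D)$ and $L\ge1$, and put $D'=D\cap[0,L]^d$. Let $A'$ be the largest diagram in $RD'$. Let $f$ be the sum of $\varepsilon\sum_ix_i$ and a smooth average of $t$ over $x+[0,\delta]^d$. Then $\nabla f\ge\varepsilon\mathbf 1$. The singular part of the derivative of $t$ is nonnegative, so Fatou's lemma gives
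$$\liminf_{\delta\to0}\int_{D'}\sigma(\nabla f)\ge\int_{D'}\sigma(\nabla t).$$

Tile the lattice by boxes of side $m=\lfloor rR\rfloor$, with $r$ small. On each box contained in $A'$, take any increasing map within $\varepsilon m/4$ of a tangent map of $Rf(\cdot/R)$ at a point of that box. On the other sites of $A'$, which number $O(r)R^d$, take any values in $Rf(x/R)+[0,\varepsilon]$. All these values are within $\varepsilon m$ of $Rf(\cdot/R)$.

Gluing produces increasing maps with values in a fixed interval of length $R(1+CL\varepsilon)$. By (4), letting $r\to0$,
$$\liminf_RG(A')\ge\int_{D'}\sigma(\nabla f)-CL\varepsilon.$$
Let $\delta\to0$, then $\varepsilon\to0$, then $L\to\infty$, using Lemma 8 in the last step. We obtain $\liminf_RG(A)\ge\mathcal E_D(t)$.

*Consequences.* Cover the compact set $\mathcal M(D)$ by finitely many neighbourhoods as in (10). Together with the lower bound, this shows that $G(A)\to V(D)$. Lemma 8 then shows that $V$ is finite and, by passing through intersections, that it is continuous on $\mathcal K_M$.

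The same covering argument shows that $t^A$ lies in a given compact set without maximizers with probability tending to $0$. In particular, a maximizer exists.

Let $t$ be a maximizer, and let $\varphi$ be an increasing $C^1$ diffeomorphism of $[0,1]$. By (3), $\mathcal E_D(\varphi\circ t)=\mathcal E_D(t)+\int_D\log\varphi'(t)$. The first variation at the identity shows that $t$ is uniformly distributed on $[0,1]$ under normalized Lebesgue measure on $D$.

If $t'$ is another maximizer, then $\mathcal E_D(t\vee t')+\mathcal E_D(t\wedge t')=2V(D)$. So $t\vee t'$ and $t\wedge t'$ are maximizers. They have the same integral over $D$, whence $t=t'$. Therefore $t^A\to t_D$ in probability, which proves (ii). ∎

Put $\Phi_1D=D$, and $\Phi_sD=\emptyset$ if $D$ is null. Lemma 3 and the Markov property pass to the limit. Thus $\Phi_s$ preserves inclusion, and
$$|\Phi_sD\triangle\Phi_sD'|\le s|D\triangle D'|,\qquad\Phi_s\Phi_{s'}=\Phi_{ss'},\qquad\Phi_s(\lambda D)=\lambda\Phi_sD.\tag{11}$$
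The last identity holds because $R$ is an arbitrary real parameter.

Define $\Psi D=2^{1/d}\Phi_{1/2}D$. This map preserves volume and is nonexpansive. By (1), for $D\in\mathcal K_M$ and $r\le1$,
$$|\Psi D\cap\{x_i<r\}|\le2^{-a/(2d)}Mr^{a/2}+C(d)M^{1-a/d}r^a.$$
So $\Psi$ maps $\mathcal K_M$ into itself for all large $M$. From now on $M$ is taken that large.

### 5.5. The attractor is a point

Let $\mathcal K_M^1$ be the set of members of $\mathcal K_M$ of volume $1$. It is compact and contains the unit cube.

**Proposition 10.** *There is an ideal $\Omega_d$ of volume $1$ such that $\Psi^jD\to\Omega_d$ as $j\to\infty$, uniformly in $D\in\mathcal K_M^1$, for every large $M$.*

*Proof.* Call an increasing function $t:(0,\infty)^d\to(0,\infty)$ a *profile* if its level sets $D_T=\{t\le T\}$ have positive volume and satisfy, for some $M$,
$$\Phi_sD_T=D_{sT},\qquad T^{-1/d}D_T\in\mathcal K_M\qquad(T>0,\ 0<s\le1).$$
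Then $|D_T|=T|D_1|$, and so $t(x)\ge\prod_ix_i/|D_1|$. Also, $t\wedge1$ is the maximizer of $\mathcal E_{D_1}$. By (11), the functions $ct$ and $t(\lambda\,\cdot)$ are profiles for all $c,\lambda>0$. We show that any two profiles are proportional.

*Step 1: if $t,t'$ are profiles, so are $t\vee t'$ and $t\wedge t'$.*

The map $\Psi$ sends the compact set $\bigcap_j\Psi^j\mathcal K_M$ onto itself. A nonexpansive surjection of a compact metric space is an isometry. The sets $(2^jT)^{-1/d}D_{2^jT}$, $j\in\mathbb Z$, form a two-sided orbit of $\Psi$, so they lie in this compact set. The same holds for $t'$.

Thus $|D_T\triangle D'_T|/T$ is unchanged when $T$ is doubled. By (11) it is increasing in $T$, hence constant. It follows that $|D_T\cap D'_T|$ and $|D_T\cup D'_T|$ are proportional to $T$. The inclusions
$$\Phi_s(D_T\cap D'_T)\subset D_{sT}\cap D'_{sT},\qquad\Phi_s(D_T\cup D'_T)\supset D_{sT}\cup D'_{sT}$$
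relate sets of equal volume, so they are equalities.

*Step 2: every profile is an almost everywhere limit of locally Lipschitz profiles.*

For $K>d$, put
$$t^K(x)=\inf\{\lambda^{-K}t(\lambda x):\lambda\in\mathbb Q\cap(0,1]\}.$$
By Step 1, an infimum over finitely many $\lambda$ is a profile. For $2^{-j-1}<\lambda\le2^{-j}$, the level set $\lambda^{-1}D_{\lambda^KT}$ is contained in
$$2^{1+j(1-K/d)}\,T^{1/d}E_j,\qquad E_j=(2^{-jK}T)^{-1/d}D_{2^{-jK}T}\in\mathcal K_M.$$
The dilation factors decrease geometrically. So the union of these sets, divided by $T^{1/d}$, lies in a fixed $\mathcal K_{M'}$. Since $\Phi_s$ is continuous, $t^K$ is a profile.

For rational $\lambda\le1$ and $y\ge\lambda x$, we have $t^K(y)\ge\lambda^Kt^K(x)$. Hence $t^K$ is locally Lipschitz. Finally, the bound $t(\lambda x)\ge\lambda^d\prod_ix_i/|D_1|$ shows that $t^K\to t$ at every continuity point of $t$ as $K\to\infty$.

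*Step 3: two locally Lipschitz profiles $t,t'$ are proportional.*

Put $u=\log t$, $u'=\log t'$ and $w=u'-u$. Fix an integer $J\ge1$. Let $F_j:\mathbb R\to[0,J]$ be continuous, zero on $(-\infty,-J]$ and constant on $[J,\infty)$, with slope alternately $0$ and $1$ on consecutive intervals of length $1/j$ in $[-J,J]$. Then $F_j$ converges uniformly to a function $F$ of slope $1/2$ on $[-J,J]$.

The function $u_j=u+F_j(w)$ is a finite maximum of minima of functions $u+c$ and $u'+c$. By Step 1, $e^{u_j}$ is a profile.

Put $u_\infty=u+F(w)$, $D^j=\{u_j\le0\}$ and $D^\infty=\{u_\infty\le0\}$. These ideals are contained in $D_1$, so they lie in one $\mathcal K_M$. Moreover $D^j\to D^\infty$, because $u_j\to u_\infty$ uniformly and $|\{e^{u_j}\le T\}|=T|D^j|$.

Almost everywhere, $\nabla u_j$ equals $\nabla u$ or $\nabla u'$. Since $e^{u_j}\wedge1$ is a maximizer, (3) gives
$$V(D^j)=\int_{D^j}\Big[u_j+(1-F_j'(w))\,\sigma(\nabla u)+F_j'(w)\,\sigma(\nabla u')\Big].$$

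We pass to the limit in this identity. By Proposition 9, $u$ and $\sigma(\nabla u)$ are integrable on $D_1$. Likewise $\sigma(\nabla u')$ is integrable on $D_1\cap\{|w|\le J\}$, which is contained in $\{t'\le e^J\}$.

On $\{\nabla w=0\}$ the value of $F_j'(w)$ is irrelevant. On $\{\nabla w\ne0\}$ the image of Lebesgue measure under $w$ is absolutely continuous, since a Lipschitz function has zero gradient almost everywhere on the preimage of a null set. So on that set $F_j'(w)$ converges weak-$*$ to $\chi=\frac12\mathbb 1_{\{|w|<J\}}$. By the continuity of $V$,
$$V(D^\infty)=\int_{D^\infty}\Big[u_\infty+(1-\chi)\,\sigma(\nabla u)+\chi\,\sigma(\nabla u')\Big].$$

On the other hand, $e^{u_\infty}\wedge1$ belongs to $\mathcal M(D^\infty)$. Therefore
$$V(D^\infty)\ge\int_{D^\infty}\Big[u_\infty+\sigma\big((1-\chi)\nabla u+\chi\nabla u'\big)\Big].$$
By Proposition 7, $\nabla u=\nabla u'$ almost everywhere on $D^\infty\cap\{|w|<J\}$.

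The set $D^\infty$ contains $\{t\le e^{-J}\}$. Multiply $t$ and $t'$ by a common small constant, and then let $J\to\infty$. This gives $\nabla w=0$ almost everywhere, so $w$ is constant.

*Step 4: conclusion.*

By Steps 2 and 3, all profiles are proportional almost everywhere. The compact sets $\Psi^j\mathcal K_M^1$ decrease to a nonempty set. Any point $E_0$ of that set lies on a two-sided orbit $(E_j)_{j\in\mathbb Z}$ of $\Psi$ in $\mathcal K_M^1$.

Put $D_{2^j}=2^{j/d}E_{-j}$, and define $D_T$ for other $T$ by applying $\Phi$. Then $T^{-1/d}D_T\in\mathcal K_{2M}$. These sets have volume $1$, so they contain a fixed cube $[0,r_0]^d$, and the $D_T$ exhaust the orthant. Taking open representatives, $t(x)=\inf\{T:x\in D_T\}$ is a profile with $\{t\le1\}=E_0$.

Two proportional profiles with $|D_1|=1$ are equal. Hence the limit set is a single point $\Omega_d$, which does not depend on $M$. ∎

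### 5.6. Proof of Theorem 2

Let $\mu$ be a diffuse central law, and put $E_T=T^{-1/d}\tilde\Lambda_T$. By (2),
$$\mathbb E|E_T\cap\{x_i<r\}|\le Cr^a\qquad\text{for all }r>0.$$
For $r<T^{-1/d}$ this follows from the case $k=1$, since the left side is then linear in $r$. Summing over dyadic $r$ and using Markov's inequality gives $\mathbb P[E_T\notin\mathcal K_M]\le C/M$. Also $|E_T|\to1$ in probability.

Fix $\varepsilon>0$ and a large $M$. By Proposition 10, choose $j$ such that $\Psi^j\mathcal K_M^1$ lies within $\varepsilon$ of $\Omega_d$. Along any sequence $T\to\infty$, a subsequence of $E_{2^jT}$ converges in law to a random $E\in\mathcal K$, with $\mathbb P[E\in\mathcal K_M^1]\ge1-C/M$.

Given $\tilde\Lambda_{2^jT}=A$, the set $\tilde\Lambda_T$ has the law of $A(2^{-j})$. By Proposition 9, $E_T$ converges in law to $\Psi^jE$ along the subsequence. Hence
$$\limsup_{T\to\infty}\mathbb P\big[|E_T\triangle\Omega_d|>2\varepsilon\big]\le C/M.$$
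Since $M$ is arbitrary and $|\tilde\Lambda_n\triangle\Lambda_n|=|N_n-n|$, we obtain $n^{-1/d}\Lambda_n\to\Omega_d$ in probability under every diffuse central law.

For two such laws, the independent coupling gives $W_n/n\to0$. They coincide by Proposition 1. Corollary 5 now gives the existence of $\mu_d$ and statement (ii), and (iii) has just been proved.

If $\mu_d$ is a nontrivial mixture of two central laws, both are diffuse and hence equal to $\mu_d$. So $\mu_d$ is ergodic. Finally, $\Omega_d$ contains a cube at the origin. With probability tending to one, $\Lambda_n$ therefore contains a cube at the origin with side of order $n^{1/d}$, and so every point is eventually numbered. ∎
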